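\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Bc}{\mathcal B}\newcommand{\Cc}{\mathcal C}\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}\newcommand{\Fc}{\mathcal F}\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}\newcommand{\Lc}{\mathcal L}\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}\newcommand{\Tc}{\mathcal T}
\newcommand{\tf}{\mathfrak t}\newcommand{\bb}{\mathfrak b}\newcommand{\cf}{\mathfrak c}
\newcommand{\HH}{\mathbf H}\newcommand{\one}{\mathbf 1}
\newcommand{\amax}{a_{\max}}\newcommand{\amin}{a_{\min}}
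\newcommand{\e}{\varepsilon}\newcommand{\f}{\varphi}\newcommand{\s}{\sigma}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}
\newcommand{\step}{\par\noindent$\bullet$\quad}

\title[Completeness for zero-range interactions]{Asymptotic completeness for $N$ particles with zero-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove asymptotic completeness for any number of quantum particles with zero-range interactions. In dimension two the result holds for all masses, statistics and scattering lengths. In dimension three it holds for every stable system. The scattering lengths may be complex, and absorbing short-range potentials may be added. The proof uses Mourre's method for dissipative forms, which also yields the limiting absorption principle and, in the self-adjoint case, the absence of singular continuous spectrum.
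\end{abstract}

\maketitle

\section{Introduction}

Our aim is to describe the large time behaviour of $N$ quantum particles in $\R^d$, $d\in\{2,3\}$, with zero-range interactions. We do so by treating the boundary conditions which define these interactions as form perturbations in the commutator method.

\medskip

A zero-range interaction in a pair $\s$ is given by the Bethe--Peierls condition
\begin{equation}\label{BP}
\psi(x)=\big(\Phi(x^\s)+\alpha_\s-i\theta_\s\big)\,\xi_\s(x_\s)+o(1),\qquad x^\s\to0 .
\end{equation}
Here $x^\s$ is the relative position in the pair, $x_\s$ stands for the other variables and $\Phi$ is the fundamental solution of $-\Delta$ in $\R^d$. The number $\alpha_\s-i\theta_\s$ fixes the scattering length, and $\theta_\s\geq0$ accounts for inelastic collisions. When all the $\theta_\s$ vanish, the corresponding Hamiltonian $H$ was constructed in \cite{DFT94} for $d=2$ (see also \cite{DR04}). For $d=3$ the same construction works when the energy is bounded from below, which is the case for several systems of fermions \cite{CDFMT12,MS17,MS18}.

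Asymptotic completeness is the statement that every state ends up as a superposition of freely moving bound clusters:
\begin{equation}\label{AC}
\Big\Vert e^{-itH}\f-\sum_a e^{-itH_a}\f_a\Big\Vert\xrightarrow[t\to+\infty]{}0 .
\end{equation}
The sum runs over the partitions $a$ of the particles, $H_a$ is obtained from $H$ by removing the interactions between different clusters, and in $\f_a$ the clusters are in bound states of real energy.

\medskip

For real short-range potentials, \eqref{AC} is the theorem of Sigal and Soffer \cite{SS87}. Other proofs are given in \cite{Gra90,Yaf93,HS00,Ski24}, and the long-range case is treated in \cite{Der93}. Spectral and scattering results for hard cores and strongly singular potentials can be found in \cite{BGS94,Gri98,AIIS21}. In these works the states of finite energy belong to $H^1$. This fails under \eqref{BP}: the kinetic energy is infinite, and the momentum, from which the propagation observables are built, is not controlled by $H$.

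Most of the spectral results on zero-range Hamiltonians concern the bottom of the spectrum or the location of the essential spectrum (see for instance \cite{BMO17,FS26}). For three particles with an internal structure, scattering has been studied by means of the Faddeev equations in \cite{MMM95}. To our knowledge, asymptotic completeness and even the absence of singular continuous spectrum have remained open for the $N$-body Hamiltonians defined by \eqref{BP}. As for dissipative interactions, the completeness results that we know of apply to two-body systems \cite{Dav80,FF18}.

\medskip

We prove \eqref{AC} for all $N$ in Theorem \ref{th-AC}. There is no assumption if $d=2$. If $d=3$ we only assume stability. We need no information on eigenvalues, resonances or decay of eigenfunctions at the thresholds, and the losses $\theta_\s$ need not be small.

Our starting point is the idea used by Royer \cite{Roy} for wave guides with an absorbing boundary. A boundary condition is viewed as a form perturbation which need not be closable, the conjugate operator only has to preserve the form domain, and the dissipative part is controlled by its sign. We apply this with the collision planes in the role of the boundary. The dilations change the condition \eqref{BP}, hence the domain of $H$, but they preserve the form domain. Their effect is measured by the non-closable form $\nr{\xi_\s}^2$, known as Tan's contact \cite{Tan08}, and the same form gives the loss rate \cite{BH13}. Since the estimates of \cite{Roy} are uniform with respect to the conjugate operator, we can rescale the latter and obtain a minimal velocity estimate.

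To go from resolvent estimates to completeness we follow the geometric scheme of Yafaev \cite{Yaf93} (see also \cite{Gra90,HS00}). Three points have to be added. Stability alone controls the derivatives which are tangent to the collision planes. The dissipation of these derivatives is integrable in time. Finally, the wave operators, which require a group, can be replaced by inclusions between spaces of asymptotic solutions.

\medskip

The Hamiltonians are defined in Section \ref{sec-def}, and Section \ref{sec-ex} lists systems to which the results apply. Section \ref{sec-lap} contains the Mourre estimate and the limiting absorption principle. We derive radiation estimates in Section \ref{sec-rad} and asymptotic completeness in Section \ref{sec-AC}.

\medskip

Let us fix some notation. Inner products and forms are linear in the first argument, and $q(\psi)=q(\psi,\psi)$. We write $\jp x=(1+|x|^2)^{1/2}$, $h''$ for the Hessian of a function $h$, and $\Lc(\Hc_1,\Hc_2)$ for the bounded operators between two spaces. For $I\subset\R$, $\C_{I,+}$ is the set of $z$ with $\Re z\in I$ and $\Im z>0$.

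\section{Zero-range Hamiltonians and associated cluster Hamiltonians}\label{sec-def}

In this section we define the operators and we explain how to localize in their form domains.

Let $m_1,\dots,m_N>0$. We endow $X=\{x\in(\R^d)^N:\sum m_ix_i=0\}$ with the norm $|x|^2=\sum2m_i|x_i|^2$, so that the kinetic energy is $-\Delta=p^2$ with $p=-i\nabla$. The letters $a,b,c$ denote partitions of $\{1,\dots,N\}$ into clusters, and $n_a$ is the number of clusters of $a$. We write $b\leq a$ if $b$ is finer than $a$. The extreme partitions are $\amin$ and $\amax$. A pair $\s$ is identified with the partition whose only non-trivial cluster is $\s$. Let $X_a\subset X$ be the subspace where the particles of each cluster coincide and let $X^a=X_a^\perp$. We decompose accordingly $x=x_a+x^a$ and $p=p_a+p^a$. Since $X^{a\vee b}=X^a+X^b$, there exists $C_0$ such that
\begin{equation}\label{geom}
|x^{a\vee b}|^2\leq C_0\big(|x^a|^2+|x^b|^2\big).
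\end{equation}

The particles are divided into species of identical bosons or fermions, a distinguishable particle being a species by itself. Let $G$ be the group of permutations within the species, and let $\epsilon(\pi)$ be the signature of the action of $\pi\in G$ on the fermions. We set
\[
\Hc=\{\psi\in L^2(X):\psi\circ\pi=\epsilon(\pi)\psi\text{ for all }\pi\in G\}
\]
and we denote by $\Pi$ the orthogonal projection onto $\Hc$.

The interactions are given by the following $G$-invariant data. We have a set $\Pc$ of pairs, with numbers $\alpha_\s\in\R$ and $\theta_\s\geq0$ for $\s\in\Pc$. We also have a potential $V(x)=\sum_\s V_\s(x^\s)$, possibly zero, where the sum is over all pairs, $V_\s$ is smooth and, for some $\rho>0$,
\begin{equation}\label{hypV}
\Im V_\s\leq0,\qquad|\partial^\beta V_\s(y)|\leq C_\beta\jp y^{-\rho-|\beta|}.
\end{equation}

Let $\Phi(y)=-\frac1{2\pi}\log|y|$ if $d=2$ and $\Phi(y)=\frac1{4\pi|y|}$ if $d=3$. We denote by $\Cc(\alpha)$ the space of $\psi\in\Hc$ of the form
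\begin{equation}\label{core}
\psi=\phi_0+\sum_{\s\in\Pc}\big(\Phi(x^\s)+\alpha_\s\big)\phi_\s,\qquad\phi_0,\phi_\s\in C_0^\infty(X).
\end{equation}
Here $\phi_0$ vanishes near all the planes $X_\tau$, $\tau\in\Pc$. The function $\phi_\s$ vanishes near those with $\tau\neq\s$, and near $X_\s$ it is invariant under the rotations of $x^\s$. The charges of $\psi$ are $\xi_\s\psi=\phi_\s|_{X_\s}$. Let $L\psi$ be the function which equals $-\Delta\psi$ outside the planes. Since $p^\s\phi_\s=O(|x^\s|)$ we have $L\psi\in\Hc$, and in the sense of distributions
\begin{equation}\label{distr}
-\Delta\psi=L\psi+\sum_{\s\in\Pc}(\xi_\s\psi)\,\delta(x^\s).
\end{equation}
For two elements of $\Cc(\alpha)$, the boundary term on $\{|x^\s|=r\}$ in Green's formula is $O(r^d\Phi(r)^2)$, which goes to $0$. Thus $L$ is symmetric on $\Cc(\alpha)$. We set $\tf_\alpha(\psi,\zeta)=\ip{L\psi}\zeta$.

\begin{definition}\label{def-stable}
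The system is stable if, for every subset of the particles considered as a system by itself, the form $\tf_\alpha$ is bounded from below for all values of $\alpha$.
\end{definition}

Except in Section \ref{sec-ex}, we always assume stability. Then $\tf_\alpha$ is closable, as the form of a semibounded symmetric operator. We keep the same notation for its closure.

\begin{proposition}\label{prop-form}
The domain $\Kc$ of $\tf_\alpha$ does not depend on $\alpha$, and we have continuous embeddings $H^1(X)\cap\Hc\subset\Kc\subset H^{1/4}(X)$. The charges extend to operators $\xi_\s\in\Lc(\Kc,L^2(X_\s))$, the forms $\nr{\xi_\s\psi}^2$ have relative bound $0$ with respect to $\tf_\alpha$, and
\begin{equation}\label{alpha}
\tf_{\alpha'}(\psi)=\tf_\alpha(\psi)+\sum_{\s\in\Pc}(\alpha'_\s-\alpha_\s)\nr{\xi_\s\psi}^2.
\end{equation}
\end{proposition}

\begin{proof}
\step Let $\Kc(\alpha)$ be the domain of $\tf_\alpha$. The planes have codimension $d\geq2$, so the test functions which vanish near them are dense in $H^1$. Hence $H^1\cap\Hc\subset\Kc(\alpha)$, and on this subspace $\tf_\alpha$ is the Dirichlet form.

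Let $\psi'\in\Cc(\alpha')$. After averaging its decomposition \eqref{core} over $G$, we can write $\psi'=\psi+v$ with $\psi\in\Cc(\alpha)$ and $v=\sum(\alpha_\s'-\alpha_\s)\phi_\s\in C_0^\infty\cap\Hc$. So $\psi'\in\Kc(\alpha)$, and by \eqref{distr}
\[
\tf_\alpha(\psi')=\ip{L\psi}{\psi'}+\ip v{L\psi}-\ip{\Delta v}v=\ip{L\psi'}{\psi'}-\sum_\s(\alpha'_\s-\alpha_\s)\nr{\xi_\s\psi'}^2.
\]
This is \eqref{alpha} on $\Cc(\alpha')$. We apply it with $\alpha_\s=\alpha'_\s-1/\e$. As $\tf_\alpha$ is bounded from below, we get $\sum\nr{\xi_\s\psi'}^2\leq\e\tf_{\alpha'}(\psi')+C_\e\nr{\psi'}^2$. It follows, for any $\alpha$, that the norms of $\Kc(\alpha)$ and $\Kc(\alpha')$ are equivalent on $\Cc(\alpha')$. Thus $\Kc(\alpha')\subset\Kc(\alpha)$, and we have equality by symmetry. The extension of $\xi_\s$ vanishes on $H^1\cap\Hc$, so it does not depend on $\alpha$ either.

\step Let $\mu>0$ be such that $\tf_\alpha+\mu\geq1$. By \eqref{distr}, $\psi\in\Cc(\alpha)$ is the sum of
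\begin{equation}\label{decomp}
\psi_{\rm r}=(-\Delta+\mu)^{-1}(L+\mu)\psi\quad\text{and}\quad\psi_{\rm s}=(-\Delta+\mu)^{-1}\sum_\s(\xi_\s\psi)\,\delta(x^\s).
\end{equation}
The first term is the orthogonal projection of $\psi$ onto $H^1\cap\Hc$ for the inner product $\tf_\alpha+\mu$, so $\nr{\psi_{\rm r}}_{H^1}\lesssim\nr\psi_\Kc$. Since $\jp k^{-7/2}$ is integrable on $\R^d$, the Fourier transform gives $\nr{\psi_{\rm s}}_{H^{1/4}}\lesssim\sum\nr{\xi_\s\psi}\lesssim\nr\psi_\Kc$.
\end{proof}

We now fix $\alpha$ and write $\Cc=\Cc(\alpha)$, $\tf=\tf_\alpha$. On $\Kc$ we define $q=q_0-iq_\Theta$ by
\[
q_0(\psi)=\tf(\psi)+\ip{\Re V\psi}\psi,\qquad q_\Theta(\psi)=\sum_{\s\in\Pc}\theta_\s\nr{\xi_\s\psi}^2-\ip{\Im V\psi}\psi .
\]
We choose $M$ such that $\nr\psi_\Kc^2:=q_0(\psi)+(M-1)\nr\psi^2\geq\nr\psi^2$. Let $P$ be the self-adjoint operator associated with $q_0$, and let $H$ be the operator associated with the closed sectorial form $q$. The latter is maximal dissipative, and for $\f\in\Dc(H)$ we have
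\begin{equation}\label{energy}
\nr{e^{-itH}\f}^2+2\int_0^tq_\Theta(e^{-isH}\f)\,ds=\nr\f^2 .
\end{equation}
Complex conjugation exchanges $H$ and $H^*$.

Given a partition $a$, we define a new system on $X$ by keeping only the pairs $\s\leq a$ (in $\Pc$ and in $V$) and by splitting each species according to the clusters. The corresponding objects are $G_a$, $\Pi_a$, $\Hc_a\supset\Hc$, $\Cc_a$, $\Kc_a$, $q_a$, $H_a$, and so on. The potential which has been removed is $I_a=\sum_{\s\not\leq a}V_\s$. The same construction on $X^a$ gives $\Hc^a$, $\Cc^a$, $\Kc^a$, $P^a$ and $H^a$, with $\Hc^a=\C$ and $H^a=0$ if $a=\amin$.

These systems are stable, since on $\Cc_a$ the operator $L$ is the sum of $p_a^2$ and of the operators $L$ of the clusters. An element of $\Cc_a$ belongs to $\Cc^a$ for each fixed $x_a$, and $C_0^\infty(X_a)\otimes\Cc^a\subset\Cc_a$. Therefore this tensor product is dense in $\Kc_a$ and
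\begin{equation}\label{fibre}
\Kc_a=L^2(X_a,\Kc^a)\cap H^1(X_a,\Hc^a),\qquad H_a=p_a^2+H^a,
\end{equation}
the last equality being a direct integral over the values $k$ of $p_a$. In each fibre we have $\Re\ip{(H^a+k^2+M)\phi}\phi\gtrsim\nr\phi_{\Kc^a}^2+k^2\nr\phi^2$ if $M$ is large enough. This gives
\begin{equation}\label{pa}
p_a\in\Lc(\Dc(H_a),\Kc_a).
\end{equation}

\begin{remark}\label{rem-ind}
What we prove for $H$ holds for $H_a$, which is an operator of the same type. It also holds for $H^c$, with the same proof: we replace $X$ by $X^c$, we only keep the partitions $a\leq c$, and $c$ plays the role of $\amax$. In the inductions over partitions we will therefore write the inductive step for $\amax$ only.
\end{remark}

For $\delta>0$ we set $U_a(\delta)=\{x:|x^\s|\geq\delta\jp x\text{ for all }\s\not\leq a\}$. In particular $U_{\amax}(\delta)=X$.

\begin{definition}
A vector field $v$ on $X$ is $\delta$-tangent if, for every pair $\s$, we have $v(x)\in X_\s$ when $|x^\s|<\delta\jp x$. A real smooth function $h$ is admissible if $\nabla h$ is $\delta$-tangent for some $\delta>0$. We denote by $S^r$ the space of admissible functions of the form $h(x)=\tilde h(x,1)$, where $\tilde h$ is smooth and positively homogeneous of degree $r$ on $(X\times\R)\setminus\{0\}$.
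\end{definition}

For $h\in S^r$ we have $|\partial^\beta h|\lesssim\jp x^{r-|\beta|}$. For any real smooth $h$ we set
\[
\gamma_h=\nabla h\cdot p+p\cdot\nabla h=-2i\nabla h\cdot\nabla-i\Delta h .
\]
The next lemma is a variant of the constructions of \cite{Gra90,Yaf93}.

\begin{lemma}\label{lem-g}
For $\eta>0$ small enough there exist non-negative functions $\chi_a\in S^0$ and $g_a\in S^1$ such that $\chi_{\pi a}\circ\pi=\chi_a$ and $g_{\pi a}\circ\pi=g_a$ for $\pi\in G$, and:
\begin{enumerate}[(i)]
\item $\sum_a\chi_a=1$, and $\chi_a$, $g_a$ are supported in $U_a(\eta^{N/2})\cap\{|x^a|\leq2\sqrt\eta\jp x\}$;
\item $g=\sum_ag_a$ satisfies $g\geq\jp x$ and $g''\geq\sum_a\chi_a\jp{x_a}''\geq0$;
\item $g_a=c_a\jp{x_a}$ on $U_a(3\sqrt\eta)\cap\{|x^a|<\eta^{N/2}\jp x\}$, for some $c_a>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step Let $\e_a$ be independent random variables such that the $\e_a/\eta^{n_a}$ have a common smooth density supported in $[1,2]$. We set $f_a(x)=e^{\e_a}\jp{x_a}$ and we denote by $Z_a(x)$ the event $f_a(x)=\max_bf_b(x)$. Ties have probability $0$. We define
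\[
\chi_a(x)=\mathbb P(Z_a(x)),\qquad g_a(x)=\mathbb E\big(f_a(x)\one_{Z_a(x)}\big).
\]
Let $\mu_a=|x^a|^2/\jp x^2$ and $\ell_a=-\frac12\log(1-\mu_a)$, so that $f_a=\jp xe^{\e_a-\ell_a}$ and $\ell_{\amin}=0$. Then $\chi_a$ and $g_a/\jp x$ are smooth functions of the family $(\ell_b)$, which do not depend on $\ell_b$ when $\ell_b>1$. This gives the smooth homogeneous extensions.

\step On $Z_a(x)$ we have $\ell_a\leq\e_a$, hence $\mu_a\leq4\eta^{n_a}$. Suppose that $\mu_\s<\eta^{n_a}$ for some $\s\not\leq a$, and let $b=a\vee\s$. By \eqref{geom} we have, for small $\eta$,
\[
\e_b-\ell_b\geq\eta^{n_a-1}-5C_0\eta^{n_a}>\e_a,
\]
which is a contradiction. This proves (i). Moreover, where $\mu_\s<\eta^N$ the maximum can only be attained by partitions $a\geq\s$, for which $f_a$ does not depend on $x^\s$. So our functions are admissible. On the set of (iii), a partition which attains the maximum is both coarser and finer than $a$, and (iii) follows.

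\step We have $g=\mathbb E\max_af_a\geq\jp x$. For fixed $x$ we also have $g(y)\geq\sum_a\mathbb E(e^{\e_a}\one_{Z_a(x)})\jp{y_a}$, with equality at $y=x$. Comparing the Hessians at this point gives (ii).
\end{proof}

We will also use $j_a=\chi_a/(\sum_b\chi_b^2)^{1/2}\in S^0$, for which $\sum j_a^2=1$. In what follows, the gradient of an element of $\Kc$ is always taken outside the collision planes.

\begin{lemma}\label{lem-loc}
Let $j$ be real, smooth, $G_a$-invariant and supported in some $U_a(\delta)$. Assume that $j$ and its derivatives are bounded.
\begin{enumerate}[(i)]
\item If near each $X_\s$ the function $j$ is invariant under the rotations of $x^\s$, then $j\in\Lc(\Kc,\Kc_a)$ and $\xi_\s(j\psi)=j\xi_\s\psi$.
\item If $v$ is a measurable $\delta$-tangent field, then $\nr{v\cdot\nabla\psi}\leq C_\delta\nr v_\infty\nr\psi_\Kc$.
\item If $j$ is admissible, then $\Pi j\in\Lc(\Kc_a,\Kc)$. For $\psi\in\Dc(H)$ we have $j\psi\in\Dc(H_a)$ and
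\begin{equation}\label{Hj}
H_aj\psi=jH\psi-i\gamma_j\psi-I_aj\psi .
\end{equation}
\item Let $w=\jp{x/R}^r$ with $R\geq1$ and $|r|\leq1$. Then $\nr{w\psi}_\Kc\leq\nr{w(H+M)\psi}$ for $\psi\in\Dc(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step Under the assumption of (i) we have $j\Cc\subset\Cc_a$ and $\Pi j\Cc_a\subset\Cc$. For $\psi\in\Cc$ an integration by parts, whose boundary terms are again $O(r^d\Phi(r)^2)$, gives
\begin{equation}\label{IMS}
\tf_a(j\psi)=\Re\ip{L\psi}{j^2\psi}+\nr{|\nabla j|\psi}^2 .
\end{equation}
The right-hand side does not change if $j$ is replaced by $j\circ\pi$. Let $\tilde\jmath=(K-\sum_{\pi\in G}(j\circ\pi)^2)^{1/2}$ with $K$ large. Then
\[
|G|\,\tf_a(j\psi)+\tf(\tilde\jmath\psi)=K\tf(\psi)+O(\nr\psi^2).
\]
Since $\tf$ is bounded from below, (i) follows by density.

\step We apply Lemma \ref{lem-g} with $2\sqrt\eta<\delta$. On $\supp\chi_b$ we have $v\in X_b$, so $v\cdot p\psi=\sum_bv\cdot p_b(\chi_b\psi)$. Then (ii) follows from (i) and \eqref{fibre}.

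\step For $\psi\in\Cc$ and $\zeta\in\Cc_a$ we have
\[
q_a(j\psi,\zeta)=q(\psi,\Pi j\zeta)-\ip{i\gamma_j\psi+I_aj\psi}\zeta .
\]
By (i) and (ii) this gives $|q(\psi,\Pi j\zeta)|\lesssim\nr\psi_\Kc\nr\zeta_{\Kc_a}$. Taking $\psi=\Pi j\zeta$ we see that $\Pi j$ is bounded. The identity then extends to $\Kc\times\Kc_a$, which proves (iii).

\step Let $w$ be smooth, radial and bounded with its derivatives, with $|\nabla w|\leq w$. By \eqref{IMS} and density,
\[
\Re\ip{(H+M)\psi}{w^2\psi}=q_0(w\psi)+M\nr{w\psi}^2-\nr{|\nabla w|\psi}^2\geq\nr{w\psi}_\Kc^2 .
\]
This gives (iv) if $r\leq0$. If $r>0$ we use the weight $\jp{x/R}^r\jp{\e x}^{-r}$ and let $\e$ go to $0$.
\end{proof}

\section{The planar gas and other examples}\label{sec-ex}

Here we relate our definition to the usual one and we give examples of stable systems.

Let $\mu>0$ and $\psi\in\Cc(\alpha)$, with charges $\xi_\s$. With the notation \eqref{decomp} we have
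\[
\ip{(L+\mu)\psi}\psi=\ip{(-\Delta+\mu)\psi_{\rm r}}{\psi_{\rm r}}+\sum_\s\ip{\psi_{\rm r}|_{X_\s}}{\xi_\s}.
\]
Near $0$, the Green function of $-\Delta+s$ on $\R^d$ is $\Phi-\ell(s)+o(1)$, where $\ell(s)=\frac1{4\pi}\log s+{\rm const}$ if $d=2$ and $\ell(s)=\frac1{4\pi}\sqrt s$ if $d=3$. This gives the trace of $\psi_{\rm r}=\psi-\psi_{\rm s}$, and we obtain
\begin{equation}\label{TMS}
\begin{aligned}
\tf_\alpha(\psi)+\mu\nr\psi^2={}&\nr{\nabla\psi_{\rm r}}^2+\mu\nr{\psi_{\rm r}}^2+\sum_\s\ip{\big(\alpha_\s+\ell(p_\s^2+\mu)\big)\xi_\s}{\xi_\s}\\
&-\frac1{(2\pi)^d}\sum_{\s\neq\tau}\int_X\frac{\hat\xi_\tau(k_\tau)\overline{\hat\xi_\s(k_\s)}}{k^2+\mu}\,dk .
\end{aligned}
\end{equation}
Up to normalizations, this is the Ter-Martirosyan--Skornyakov form of \cite{DFT94,FT12}. It is usually defined for $\psi_{\rm r}\in H^1$ and $\xi_\s$ in the form domain of $\ell(p_\s^2+\mu)$, and it is continuous for the corresponding norms. The space $\Cc(\alpha)$ is dense for these norms. Thus in the stable case our $\tf_\alpha$ is the closure of the usual form.

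\begin{proposition}[\cite{DFT94}]
If $d=2$, every system is stable.
\end{proposition}

\begin{proof}
Let $\s\neq\tau$. We fix the component of $k$ in $X_\s\cap X_\tau$. Since $X^\s\cap X^\tau=\{0\}$, the remaining components $y\in\R^2$ of $k_\s$ and $y'\in\R^2$ of $k_\tau$ are linear coordinates on $X^\s+X^\tau$. The kernel $(y^2+y'^2)^{-1}$ is bounded on $L^2(\R^2)$, by the Schur test with the function $|y|^{-1}$. So the last term of \eqref{TMS} is $O(\sum\nr{\xi_\s}^2)$ uniformly in $\mu$, and \eqref{TMS} is non-negative for $\mu$ large.
\end{proof}

In particular our results apply to the planar delta Bose gas, and to all planar mixtures of bosons and fermions.

For $d=3$, consider $n$ identical fermions of mass $1$ which interact with another particle of mass $m$. By \cite[Theorem 1]{MS17} the form is bounded from below, for all $n$ and $\alpha$, when an explicit quantity $\Lambda(m)$ is less than $1$. This condition is checked there analytically for $m\geq1.76$ and numerically for $m\geq0.36$. By \cite[Corollary 1]{MS18} the form is also bounded from below for $2+2$ fermions, when the mass ratio lies in an interval around $1$ whose ends are approximately $0.58$ and $1.73$. These systems and their subsystems are thus covered. Unstable systems, such as three bosons in $\R^3$, require additional three-body conditions and are not considered here.

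Finally, if $\Pc=\emptyset$ then $H$ is the $N$-body Schr\"odinger operator with the complex pair potentials \eqref{hypV}.

\section{Mourre estimate and limiting absorption principle}\label{sec-lap}

Let $\Tc^a$ be the set of all the eigenvalues of the self-adjoint operators $P^b$, $b\leq a$, and let $\Tc=\Tc^{\amax}$. The main result of this section is the following.

\begin{theorem}\label{th-lap}
The set $\Tc$ is closed and countable. Let $I\subset\R\setminus\Tc$ be compact.
\begin{enumerate}[(i)]
\item There exists $C$ such that for $R\geq1$ and $z\in\C_{I,+}$ we have
\[
\nr{\jp{x/R}^{-1}(H-z)^{-1}\jp{x/R}^{-1}}\leq CR .
\]
\item For $\kappa>\frac12$ the operator $\jp x^{-\kappa}(H-z)^{-1}\jp x^{-\kappa}$ is bounded uniformly in $z\in\C_{I,+}$. It has a norm limit when $\Im z\searrow0$, which is continuous in $\Re z\in I$.
\end{enumerate}
In particular, if $q_\Theta=0$ then $H$ has no singular continuous spectrum.
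\end{theorem}

The theorem holds for $H_a$ with the same set $\Tc$. Indeed, the internal operator of the system $a$ for a partition $b\not\leq a$ contains a free Laplacian, so it has no eigenvalue.

We use the following abstract result. It is Theorem 4.1 of \cite{Roy} in the case $\beta=0$. In this statement $q_0$ is any closed, densely defined, semibounded form with domain $\Kc$, and $q_\Theta$ is non-negative and $q_0$-bounded. The commutators are those of $P,H\in\Lc(\Kc,\Kc^*)$.

\begin{theorem}[\cite{Roy}]\label{th-Roy}
Let $A$ be a self-adjoint operator whose unitary group preserves $\Kc$. Assume that $B_0=[P,iA]$, $B=[H,iA]$ and $[B,iA]$ extend to elements of $\Lc(\Kc,\Kc^*)$. Let $J$ be an open interval, $\nu\in(0,1]$ and $\Upsilon\geq0$. Assume that
\[
\one_J(P)B_0\one_J(P)\geq\nu\one_J(P),\qquad\nr B\leq\sqrt\nu\,\Upsilon,\qquad\nr B\nr{B_0}+\nr{[B,A]}\leq\nu\Upsilon .
\]
Let $I\subset J$ be a compact interval and $\kappa>\frac12$. Then
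\[
\nr{\jp A^{-\kappa}(H-z)^{-1}\jp A^{-\kappa}}\leq C/\nu,\qquad z\in\C_{I,+},
\]
where $C$ does not depend on $\nu$ and depends on $A$ only through $\Upsilon$. This operator has a norm limit when $\Im z\searrow0$, which is continuous in $\Re z$.
\end{theorem}

We take $A=\frac12(x\cdot p+p\cdot x)$, so that $e^{isA}\psi=e^{s\dim X/2}\psi(e^s\cdot)$. This operator maps $\Cc(\alpha)$ onto $\Cc(\alpha(s))$, where $\alpha(s)=\alpha-\frac s{2\pi}$ if $d=2$ and $\alpha(s)=e^s\alpha$ if $d=3$. Moreover
\[
\tf_{\alpha(s)}(e^{isA}\psi)=e^{2s}\tf_\alpha(\psi),\qquad\nr{\xi_\s e^{isA}\psi}^2=e^{(4-d)s}\nr{\xi_\s\psi}^2 .
\]
With \eqref{alpha} we get
\begin{equation}\label{dil}
q(e^{isA}\psi)=e^{2s}\tf(\psi)+e^{(4-d)s}\sum_{\s\in\Pc}\big(\alpha_\s-\alpha_\s(s)-i\theta_\s\big)\nr{\xi_\s\psi}^2+\ip{V(e^{-s}\cdot)\psi}\psi .
\end{equation}
Thus $e^{isA}$ is bounded on $\Kc$, locally uniformly in $s$, and \eqref{dil} defines a smooth function of $s$ for the norm of $\Lc(\Kc,\Kc^*)$. Its derivatives at $0$ are the iterated commutators of $H$ with $iA$. In particular the form of $B_0$ is
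\[
\bb(\psi)=2\tf(\psi)-\sum_{\s\in\Pc}\frac{d\alpha_\s}{ds}(0)\nr{\xi_\s\psi}^2-\ip{(x\cdot\nabla\Re V)\psi}\psi .
\]
It is bounded from below by Proposition \ref{prop-form}. We define $\bb_a$ and $\bb^a$ in the same way, and we have $\bb_a=2p_a^2+\bb^a$.

If $\psi$ is an eigenvector of $P$ and $\zeta_s=e^{-isA}\psi$, then $q_0(e^{isA}\psi,e^{isA}\zeta_s)-q_0(\psi,\zeta_s)=0$. We divide by $s$ and use that $\zeta_s\to\psi$ weakly in $\Kc$. This gives the virial identity
\begin{equation}\label{virial}
\bb(\psi)=0 .
\end{equation}

The Mourre estimate \cite{Mou81} is now proved by an induction in the spirit of \cite{PSS81,FH82}.

\begin{proposition}\label{prop-Mourre}
For every partition $a$ the set $\Tc^a$ is closed and countable. Given $\e>0$ and a compact set $I\subset\R$, there exists $C$ such that for $E\in I$ and $\psi\in\Dc(P^a)$ we have
\begin{equation}\label{Mourre}
\bb^a(\psi)\geq\big(2\dist(E,\Tc^a)-\e\big)\nr\psi^2-C\nr{(P^a-E)\psi}^2 .
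\end{equation}
\end{proposition}

\begin{proof}
\step For $\amin$ the estimate reads $0\geq2|E|-\e-CE^2$, which is true with $C=1/\e$. We assume the result for all $b\neq\amax$, and we denote by $\Tc'$ the union of the corresponding sets $\Tc^b$. For such a partition $b$ we have
\begin{equation}\label{Mourre-b}
\bb_b(\psi)\geq\big(2\dist(E,\Tc')-\e\big)\nr\psi^2-C\nr{(P_b-E)\psi}^2 .
\end{equation}
Indeed, in the fibres $p_b=k$ with $|k|$ large this follows from the semiboundedness of $\bb^b$. In the other fibres we apply \eqref{Mourre} at the energy $E-k^2$, and we use that $k^2+\dist(E-k^2,\Tc^b)\geq\dist(E,\Tc')$.

\step Let $\f_n\in\Dc(P)$ be such that $\f_n\to0$ weakly and $(P-E)\f_n\to0$. We claim that
\begin{equation}\label{Weyl}
\liminf_{n\to\infty}\big(\bb(\f_n)-2\dist(E,\Tc')\nr{\f_n}^2\big)\geq0 .
\end{equation}
The sequence is bounded in $\Kc\subset H^{1/4}$, so it goes to $0$ in $L^2_{\rm loc}$. For $R\geq1$ let $j_b^R=j_b(\cdot/R)$. These functions are admissible with a constant $\delta$ independent of $R$. By \eqref{IMS} we have
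\[
\bb(\f_n)=\sum_b\bb_b(j_b^R\f_n)+\ip{r_R\f_n}{\f_n},
\]
where $r_R$ is a bounded function which vanishes at infinity. The last term goes to $0$. For $b=\amax$ the function $j_b^R$ has compact support, so $j_b^R\f_n\to0$ and $\liminf\bb(j_b^R\f_n)\geq0$. For the other $b$, \eqref{Hj} (applied to $P$) and Lemma \ref{lem-loc}(ii) give $\limsup\nr{(P_b-E)j_b^R\f_n}\lesssim1/R$. We apply \eqref{Mourre-b}, we let $R\to\infty$ and then $\e\to0$. This proves \eqref{Weyl}.

\step By \eqref{virial} and \eqref{Weyl}, the eigenvalues of an orthonormal sequence of eigenvectors of $P$ can only accumulate in $\Tc'$. Hence $\Tc$ is closed and countable.

If \eqref{Mourre} fails for $\amax$, there exist unit vectors $\psi_n$ and $E_n\to E$ such that
\[
\bb(\psi_n)\leq2\dist(E_n,\Tc)-\e-n\nr{(P-E_n)\psi_n}^2 .
\]
Since $\bb$ is bounded from below we have $(P-E)\psi_n\to0$. After extraction, $\psi_n$ converges weakly in $\Kc$ to some $\psi\in\ker(P-E)$. If $\psi=0$ this contradicts \eqref{Weyl}. Otherwise $E\in\Tc$, and by \eqref{virial} we have $\bb(\psi_n-\psi)=\bb(\psi_n)+o(1)\leq-\e+o(1)$. This again contradicts \eqref{Weyl}.
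\end{proof}

Let $\Rc=(H+M)^{-1}$. Since $p$ is not $H$-bounded, some care is needed to replace $A$ by $x$ in the weights. We use the following lemma, which is proved after the theorem.

\begin{lemma}\label{lem-weights}
The operator $\jp{A/R}\Rc^2\jp{x/R}^{-1}$ is bounded uniformly in $R\geq1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th-lap}]
By \eqref{Mourre}, each point of $I$ has a neighbourhood $J$ such that $\one_J(P)B_0\one_J(P)\geq\nu_0\one_J(P)$ for some $\nu_0\in(0,1]$. If $A$ is replaced by $A/R$, the first commutators are divided by $R$ and the second one by $R^2$. So Theorem \ref{th-Roy} applies to $A/R$, with $\nu=\nu_0/R$ and $\Upsilon$ independent of $R\geq1$. We may assume that $\Im z\leq1$, and we write
\[
(H-z)^{-1}=\sum_{n=1}^4(z+M)^{n-1}\Rc^n+(z+M)^4\,\Rc^2(H-z)^{-1}\Rc^2 .
\]
By conjugation, Lemma \ref{lem-weights} also holds for $\Rc^*$. This gives (i). By interpolation $\jp A^\kappa\Rc^2\jp x^{-\kappa}$ is bounded for $\kappa\in[0,1]$, and (ii) follows in the same way.
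\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-weights}]
Let $w=\jp{x/R}^{-1}$ and $h=R\jp{x/R}$, so that $|\nabla h|\leq1$. The functions $e^{\pm ih}$ preserve $\Cc$, and
\[
\tf(e^{\pm ih}\psi)=\tf(\psi)\pm\ip{\gamma_h\psi}\psi+\nr{|\nabla h|\psi}^2 .
\]
As $\tf$ is bounded from below, we get $|\ip{\gamma_h\psi}\psi|\lesssim\nr\psi_\Kc^2$. We have $\Cc\subset\Dc(A)$ and $2Aw=R\gamma_h-ix\cdot\nabla w$. By polarization, $\nr{Aw\psi}_{\Kc^*}\lesssim R\nr\psi_\Kc$ for $\psi\in\Cc$.

Let $H_s\in\Lc(\Kc,\Kc^*)$ be the operator of the form \eqref{dil}, and let $\phi\in\Dc(A)$. Then $e^{-isA}\Rc\phi=(H_s+M)^{-1}e^{-isA}\phi$ is differentiable at $s=0$, and
\[
\nr{A\Rc\phi}\leq\nr{\Rc B\Rc\phi}+\nr{\Rc A\phi}\lesssim\nr\phi+\nr{A\phi}_{\Kc^*}.
\]
We take $\phi=w\psi$. Since $A$ is closed, $(A/R)\Rc w$ is uniformly bounded in $\Lc(\Kc,\Hc)$. Finally $w^{-1}\Rc w$ is uniformly bounded in $\Lc(\Hc,\Kc)$ by Lemma \ref{lem-loc}(iv).
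\end{proof}

\section{Radiation estimates}\label{sec-rad}

From now on we assume that $\rho>1$ in \eqref{hypV}, and we fix $\kappa=\min(\rho/2,1)>\frac12$.

We have no functional calculus for $H$, so we localize in energy by a convolution in time. For $f\in C_0^\infty(\R)$ and $\f\in\Hc$ we set $\check f(t)=\frac1{2\pi}\int e^{-it\lambda}f(\lambda)\,d\lambda$ and
\[
u_{f,\f}(t)=\int_0^{+\infty}\check f(t-s)\,e^{-isH}\f\,ds,\qquad t\in\R .
\]
An integration by parts shows that $u=u_{f,\f}$ belongs to $C^\infty(\R,\Dc(H))$, with
\begin{equation}\label{equ}
\partial_tu=-iHu+\check f\f,\qquad i\partial_tu=u_{\lambda f,\f}.
\end{equation}
The norm $\nr{u(t)}_{\Dc(H)}$ is $O(\nr\f)$ uniformly in $t$, and it decays rapidly when $t\to-\infty$. If $f_1\in C_0^\infty(\R)$ equals $1$ on $\supp f$, then $\check f_1*u=u$.

\begin{theorem}\label{th-rad}
Let $f\in C_0^\infty(\R\setminus\Tc)$ and let $g$ be given by Lemma \ref{lem-g}. There exists $C$ such that for $\f\in\Hc$ and $R\geq1$ the function $u=u_{f,\f}$ satisfies
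\begin{align}
\int_\R\nr{\jp{x/R}^{-1}u}^2dt&\leq CR\nr\f^2,\label{est1}\\
\int_\R\Big(\nr{\jp x^{-\kappa}u}_\Kc^2+q_\Theta(u)\Big)dt&\leq C\nr\f^2,\label{est2}\\
\int_\R\ip{g''\nabla u}{\nabla u}dt&\leq C\nr\f^2.\label{est3}
\end{align}
\end{theorem}

The columns of $(g'')^{1/2}$ are bounded tangent fields, so the form in \eqref{est3} is bounded on $\Kc$. Similarly, for $h\in S^1$ the operator $\gamma_h$ is symmetric on $\Kc$ and bounded from $\Kc$ to $L^2(X)$. We first compute its commutator with the Hamiltonians.

\begin{lemma}\label{lem-comm}
Let $h\in S^1$ be $G_a$-invariant and supported in some $U_a(\delta)$. Let $\psi\in\Dc(H)$. Then $\gamma_h\psi\in\Kc_a$, and for $\zeta\in\Kc_a$ we have
\begin{equation}\label{comm}
q_a(\gamma_h\psi,\zeta)-\ip{H\psi}{\gamma_h\zeta}=-i\,\cf_h(\psi,\zeta),
\end{equation}
where
\begin{equation}\label{ch}
\big|\cf_h(\psi,\zeta)-4\ip{h''\nabla\psi}{\nabla\zeta}\big|\lesssim\nr{\jp x^{-\kappa}\psi}_\Kc\nr{\jp x^{-\kappa}\zeta}.
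\end{equation}
Moreover $\pm h''\leq Cg''$ if $g$ is given by Lemma \ref{lem-g} with $\eta$ small enough.
\end{lemma}

\begin{proof}
\step We may assume that $\nabla h$ is $\delta$-tangent, and we choose $2\sqrt\eta<\delta$. Let $x\in\supp\chi_b$. The Hessian of $\tilde h$ at $(x,1)$ is $O(\jp x^{-1})$. Its kernel contains $X^b\times\{0\}$ by admissibility and $(x,1)$ by homogeneity, hence also $(x_b,1)$. For $y\in X$ this gives
\[
|h''(x)(y,y)|\lesssim\frac1{\jp x}\Big(|y_b|^2-\frac{(x_b\cdot y_b)^2}{\jp{x_b}^2}\Big)\leq\jp{x_b}''(y,y).
\]
The last statement now follows from Lemma \ref{lem-g}(ii).

\step Near $X_\s$, $\gamma_h$ is a symmetric differential operator in the variable $x_\s$ alone. So $\gamma_h\Cc\subset\Cc_a$, $\Pi\gamma_h\Cc_a\subset\Cc$, and $\gamma_h$ commutes with the charges. Outside the planes we have $i[-\Delta,\gamma_h]=4p\cdot h''p-\Delta^2h$. For $\psi\in\Cc$ and $\zeta\in\Cc_a$ we integrate by parts, which only involves directions tangent to the planes, and we obtain
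\begin{equation}\label{comm0}
q_a(\gamma_h\psi,\zeta)-q(\psi,\Pi\gamma_h\zeta)=-i\,\cf_h(\psi,\zeta)
\end{equation}
with
\[
\cf_h(\psi,\zeta)=4\ip{h''\nabla\psi}{\nabla\zeta}-\ip{(\Delta^2h+2\nabla h\cdot\nabla V)\psi}\zeta-i\ip{I_a\gamma_h\psi}\zeta .
\]
The function $\nabla h\cdot\nabla V_\s$ is supported in $\{|x^\s|\geq\delta\jp x\}$, and $I_a=O(\jp x^{-\rho})$ on $\supp h$. With Lemma \ref{lem-loc}(ii) this gives \eqref{ch}. In particular $\cf_h$ is bounded on $\Kc\times\Kc_a$.

\step Now let $\psi\in\Dc(H)$ and $\psi_b=j_b\psi$. By Lemma \ref{lem-loc}(iii) and \eqref{pa} we have $p_b\psi_b\in\Kc_b$. By mollification in $x_b$ and density, there exist $\psi_{b,n}\in\Cc_b$ such that $\psi_{b,n}\to\psi_b$ and $p_b\psi_{b,n}\to p_b\psi_b$ in $\Kc_b$. After averaging over $G$ we can assume that $\psi_{\pi b,n}\circ\pi=\epsilon(\pi)\psi_{b,n}$. Then $\psi_n=\sum_bj_b\psi_{b,n}=\sum_b\Pi j_b\psi_{b,n}$ belongs to $\Cc$ and converges to $\psi$ in $\Kc$.

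The supports of $j_b$ and $h$ can only meet if $b\leq a$, and on $\supp j_b$ we have $\nabla h\in X_b$. Hence
\begin{equation}\label{gam}
\gamma_h\psi_n=\sum_{b\leq a}\Pi_a\Big(2j_b(\nabla h)_b\cdot p_b\psi_{b,n}-i(2\nabla h\cdot\nabla j_b+j_b\Delta h)\,\psi_{b,n}\Big).
\end{equation}
The coefficients satisfy the assumptions of Lemma \ref{lem-loc}(iii) for the system $a$ and the partition $b$. So $\gamma_h\psi_n$ converges in $\Kc_a$, necessarily to $\gamma_h\psi$, and \eqref{gam} holds without the index $n$. Taking the limit in \eqref{comm0} gives \eqref{comm} for $\zeta\in\Cc_a$, and then for $\zeta\in\Kc_a$ by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-rad}]
\step We begin with a local version of Kato's smoothness theorem \cite{Kat66} (see \cite[Section 6]{Roy} for dissipative operators). Let $w$ be a bounded real radial function such that $\nr{w(H-z)^{-1}w}\leq K$ on $\C_{\supp f,+}$. We claim that
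\begin{equation}\label{Kato}
\int_\R\nr{wu}^2dt\leq2K\nr f_\infty^2\nr\f^2 .
\end{equation}
By Fatou's lemma it is enough to prove this with $H$ replaced by $H-i\e$, $\e>0$. Given a Schwartz function $y:\R\to\Hc$, we set
\[
F(s)=w\int_\R\overline{\check f(t-s)}\,y(t)\,dt,\qquad v(t)=\int_t^{+\infty}e^{i(s-t)H^*}F(s)\,ds .
\]
Then $\int\ip{wu}y\,dt=\ip\f{v(0)}$. Plancherel's theorem gives $\nr{wv}_{L^2}\leq K\nr f_\infty\nr y_{L^2}$. Since $\partial_tv=-iH^*v-F$ and $H$ is dissipative, we have
\[
\nr{v(0)}^2\leq2\int_0^{+\infty}|\ip Fv|\,dt\leq2K\nr f_\infty^2\nr y_{L^2}^2 .
\]
(The first inequality is obtained by differentiating $\nr v^2$ if $F$ takes its values in $\Dc(H^*)$, and by density in general.) This proves \eqref{Kato}.

With Theorem \ref{th-lap} we get \eqref{est1} and $\int\nr{\jp x^{-\kappa}u}^2dt\lesssim\nr\f^2$. The first part of \eqref{est2} follows by Lemma \ref{lem-loc}(iv) and \eqref{equ}. The second part follows from \eqref{energy} and Young's inequality if $\f\in\Dc(H)$, and then for all $\f$ by Fatou's lemma.

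\step We now prove that
\begin{equation}\label{diss}
\int_\R q_\Theta(\gamma_gu)\,dt\lesssim\nr\f^2 .
\end{equation}
Let $(j_b)$ be the partition used in the proof of Lemma \ref{lem-comm} for $h=g$ and $a=\amax$, and let $u_b=j_bu$. If $j$ is one of the coefficients in \eqref{gam}, then
\[
q_\Theta(\Pi j\zeta)\lesssim q_{\Theta,b}(\zeta)+\nr{\jp x^{-\kappa}\zeta}^2,\qquad\zeta\in\Kc_b .
\]
Indeed, for $\zeta\in\Cc_b$ the expression which defines $q_\Theta(j\zeta)$ does not increase under averaging over $G$, and $I_bj^2=O(\jp x^{-2\kappa})$. We also have $q_{\Theta,b}(u_b)\leq q_\Theta(u)$ and $\nr{\jp x^{-\kappa}p_bu_b}\lesssim\nr{\jp x^{-\kappa}u}_\Kc$. By \eqref{gam} and \eqref{est2}, it only remains to estimate $\int q_{\Theta,b}(p_bu_b)\,dt$.

The form $q_{\Theta,b}$ is a direct integral over $p_b$, so for any $K>0$
\[
q_{\Theta,b}\big(\one_{|p_b|\leq K}\,p_bu_b\big)\leq K^2q_{\Theta,b}(u_b).
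\]
For the large momenta we use the equation. By \eqref{Hj} and \eqref{equ},
\[
(i\partial_t-H_b)u_b=r_b:=i\check fj_b\f+i\gamma_{j_b}u+I_bj_bu .
\]
The coefficients of the last two terms are $O(\jp x^{-1})$, so $\nr{r_b}_{L^2(\R,\Hc_b)}\lesssim\nr\f$ by Lemma \ref{lem-loc}(ii) and \eqref{est2}. Let $f_1\in C_0^\infty(\R)$ be equal to $1$ on $\supp f$. We choose $K$ such that $P^b+K^2-\lambda\geq1$ for $\lambda\in\supp f_1$. Then
\[
Q(\lambda)=f_1(\lambda)(\lambda-H_b)^{-1}\one_{|p_b|>K}
\]
is well defined fibrewise. It is a smooth compactly supported function with values in $\Lc(\Hc_b,\Dc(H_b))$, and $\one_{|p_b|>K}u_b=\check Q*r_b$. By Young's inequality and \eqref{pa}, the norm of $\one_{|p_b|>K}p_bu_b$ in $L^2(\R,\Kc_b)$ is $O(\nr\f)$. This proves \eqref{diss}.

\step The imaginary part of \eqref{comm}, with $h=g$, $a=\amax$ and $\psi=\zeta=u$, reads $2\Im q_0(u,\gamma_gu)=\Re\cf_g(u,u)$. With \eqref{equ} we obtain
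\begin{equation}\label{Heis}
\frac d{dt}\ip{\gamma_gu}u=\Re\cf_g(u,u)-2\Re q_\Theta(u,\gamma_gu)+2\Re\ip{\check f\f}{\gamma_gu}.
\end{equation}
We integrate this equality. We have $|\ip{\gamma_gu}u|\lesssim\nr\f^2$, so \eqref{est3} follows from \eqref{ch}, \eqref{est2}, \eqref{diss} and the Cauchy--Schwarz inequality for $q_\Theta$.
\end{proof}

\section{Asymptotic completeness}\label{sec-AC}

Let $\Hc^a_{\rm bd}$ be the closed span of the eigenvectors of $H^a$ with real eigenvalues, and let $\Hc_{a,\rm bd}=L^2(X_a)\otimes\Hc^a_{\rm bd}$. If $H^a\omega=E\omega$ with $E\in\R$, then $q^a_\Theta(\omega)=0$, so $P^a\omega=E\omega$ by the Cauchy--Schwarz inequality. Thus on $\Hc_{a,\rm bd}$ the semigroup $e^{-itH_a}$ coincides with the unitary group $e^{-itP_a}$. The space of asymptotic states is
\[
\Hc_{\rm as}=\Big\{(\f_a)\in\bigoplus_a\Hc_{a,\rm bd}:\f_{\pi a}\circ\pi=\epsilon(\pi)\f_a\text{ for all }\pi\in G\Big\}.
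\]
The component $\amax$ corresponds to the bound states of the whole system.

\begin{theorem}\label{th-AC}
Assume that $d=2$, or that $d=3$ and the system is stable. Assume that \eqref{hypV} holds with $\rho>1$.
\begin{enumerate}[(i)]
\item For every $\f\in\Hc$ there is a unique $W\f=(\f_a)\in\Hc_{\rm as}$ such that \eqref{AC} holds.
\item We have $\nr{W\f}=\lim_{t\to+\infty}\nr{e^{-itH}\f}$, and the range of $W$ is dense in $\Hc_{\rm as}$.
\item If $q_\Theta=0$ then $W$ is unitary. In other words, the wave operator $(\f_a)\mapsto\lim_{t\to+\infty}e^{itH}\sum_ae^{-itH_a}\f_a$ exists and is unitary from $\Hc_{\rm as}$ onto $\Hc$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the dissipative case we do not claim that the range of $W$ is closed. Already for two particles this depends on the spectral singularities of $H$, see \cite{FF18}.
\end{remark}

Let $\Bc$ be the space of bounded continuous functions from $\R_+$ to $L^2(X)$, modulo those which go to $0$. It is a Banach space for $\nr u_\Bc=\limsup_{t\to+\infty}\nr{u(t)}$, and a function defined for large $t$ determines an element of $\Bc$. We denote by $\Ec(H)$ the closure in $\Bc$ of the vector space of solutions
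\[
t\mapsto e^{-i(t-T)H}\f,\qquad\f\in\Hc,\quad T\geq0 .
\]
The norm of a solution has a limit, so $\Ec(H)$ is a Hilbert space for the inner product $\lim\ip{u(t)}{v(t)}$. The translations $u\mapsto u(\cdot+s)$ form a strongly continuous unitary group $e^{-is\HH}$ on $\Ec(H)$. This is a realization of the unitary asymptote of the semigroup \cite{SNF}. Let $[\f]$ be the class of $t\mapsto e^{-itH}\f$. Approximating the convolution by Riemann sums, we see that
\begin{equation}\label{fH}
u_{f,\f}=f(\HH)[\f]\quad\text{in }\Bc .
\end{equation}
We define $\Ec(H_a)$ and $u^a_{f,\zeta}$ similarly, with $H_a$ instead of $H$.

\begin{proposition}\label{prop-transfer}
Let $h$ be as in Lemma \ref{lem-comm} and $f\in C_0^\infty(\R\setminus\Tc)$. For $\f\in\Hc$ and $\zeta\in\Hc_a$ we have
\[
\gamma_hu_{f,\f}\in\Ec(H_a)\qquad\text{and}\qquad\Pi\gamma_hu^a_{f,\zeta}\in\Ec(H).
\]
\end{proposition}

\begin{proof}
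\step Let $u=u_{f,\f}$, and let $f_1\in C_0^\infty(\R\setminus\Tc)$ be equal to $1$ on $\supp f$. For $t\geq T\geq0$ and $\zeta\in\Hc_a$, let $v(s)$ be the complex conjugate of $u^a_{f_1,\bar\zeta}(t-s)$. Then $v(s)\to0$ when $s\to+\infty$, and for $\phi\in\Hc_a$ we have
\[
\partial_sv=-iH_a^*v-\overline{\check f_1(t-s)}\,\zeta,\qquad\ip\phi{v(s)}=\ip{u^a_{f_1,\phi}(t-s)}\zeta .
\]
By \eqref{equ} and \eqref{comm},
\[
\frac d{ds}\ip{\gamma_hu}v=\cf_h(u,v)+\check f(s)\ip\f{\gamma_hv}-\check f_1(t-s)\ip{\gamma_hu}\zeta .
\]
We integrate over $[T,+\infty)$. With $\phi_T=\gamma_hu(T)$ this gives
\[
\ip{\int_T^{+\infty}\check f_1(t-s)\gamma_hu(s)\,ds-u^a_{f_1,\phi_T}(t-T)}\zeta=\int_T^{+\infty}\big(\cf_h(u,v)+\check f\ip\f{\gamma_hv}\big)ds .
\]
We use \eqref{ch}, the bound $\pm h''\leq Cg''$ and Theorem \ref{th-rad} for both $H$ and $H_a$. The right-hand side is then bounded by $\e(T)\nr\zeta$, where $\e(T)$ does not depend on $t$ or $\zeta$ and goes to $0$ when $T\to+\infty$. Since $\check f_1*u=u$, the integral on the left is $\gamma_hu(t)+o(1)$ when $t\to+\infty$. By \eqref{fH} for $H_a$, the distance from $\gamma_hu$ to $\Ec(H_a)$ is therefore at most $\e(T)$. This proves the first statement.

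\step For $u\in\Dc(H_a)$ and $v\in\Dc(H^*)$, the identity \eqref{comm} with $\psi=\bar v$ and $\zeta=\bar u$ reads
\[
\ip{\Pi\gamma_hu}{H^*v}-\ip{H_au}{\gamma_hv}=-i\,\cf_h(\bar v,\bar u).
\]
So the same proof applies with the roles of $H$ and $H_a$ exchanged.
\end{proof}

The next statement says that the part of a solution which is not absorbed escapes with a positive speed. This is where we use the dependence on $R$ in Theorem \ref{th-lap}.

\begin{proposition}\label{prop-dense}
Let $I$ be an open interval with compact closure in $\R\setminus\Tc$, and let $\Ec_I=\one_I(\HH)\Ec(H)$. Let $\Ec_I^0$ be the span of the $u_{f,\f}$ with $f\in C_0^\infty(I)$ and $\f\in\Hc$ compactly supported. If $g$ is given by Lemma \ref{lem-g}, then $\gamma_g\Ec_I^0$ is a dense subspace of $\Ec_I$.
\end{proposition}

\begin{proof}
\step The space $\Ec_I^0$ is invariant under translations, and by \eqref{fH} it is dense in $\Ec_I$. For $u\in\Ec_I^0$ we have $Hu=\HH u$ in $\Bc$ by \eqref{equ}, so
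\[
\nr{\gamma_gu}_\Bc\lesssim\nr u_\Bc+\nr{\HH u}_\Bc\lesssim\nr u_\Bc .
\]
By Proposition \ref{prop-transfer} with $a=\amax$, $\gamma_g$ extends to a bounded operator $\Gamma:\Ec_I\to\Ec(H)$. It commutes with translations, so its range is in $\Ec_I$. Then $\Gamma$ is self-adjoint on $\Ec_I$, and it is enough to prove that it is injective.

\step Let $u\in\Ec^0_I$, $F=\partial_tu+iHu$ and $g_\e=g/(1+\e g)$. We compute as for \eqref{Heis}, using \eqref{Hj} instead of \eqref{comm}. Since $q_\Theta(u,g_\e u)\geq0$ we get
\[
\frac d{dt}\ip{g_\e u}u\leq\ip{\gamma_{g_\e}u}u+2\nr{gF}\nr u .
\]
The last term is integrable in time. We integrate over $(-\infty,t]$ and let $\e\to0$. This gives $\ip{gu(t)}{u(t)}\leq C+\int_0^t\ip{\gamma_gu}u\,ds$. As $g\geq|x|$, we obtain for all $c>0$
\begin{equation}\label{fast}
\limsup_{t\to+\infty}\nr{\one_{|x|\geq ct}\,u(t)}^2\leq c^{-1}\ip{\Gamma u}u .
\end{equation}
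On the other hand, \eqref{est1} with $R=cT$ gives
\begin{equation}\label{slow}
\lim_{c\to0}\ \limsup_{T\to+\infty}\frac1T\int_0^T\nr{\one_{|x|<ct}\,u(t)}^2dt=0 .
\end{equation}
Both \eqref{fast} and \eqref{slow} extend by density to all $u\in\Ec_I$. If $\Gamma u=0$, they show that the time average of $\nr{u(t)}^2$ goes to $0$, so $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-AC}]
\step Let $a\neq\amax$. We say that $\phi\otimes\omega\in\Hc_{a,\rm bd}$ is regular if $H^a\omega=E\omega$ with $E\in\R$, and if $\hat\phi$ is smooth and compactly supported in
\[
\{k\in X_a:k^2+E\notin\Tc\text{ and }k\notin X_\s\text{ for all }\s\not\leq a\}.
\]
This set is open and has full measure, so the regular vectors span a dense subspace of $\Hc_{a,\rm bd}$. Let $Y$ be a compact neighbourhood of $\supp\hat\phi$ in this set. By non-stationary phase, $e^{-itp_a^2}\phi$ is supported in $2tY$ up to an error which goes to $0$ in $H^1(X_a)$.

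It follows that for $\f_a\in\Hc_{a,\rm bd}$, $\s\not\leq a$ and $R>0$ we have $\one_{|x^\s|\leq R}\,e^{-itH_a}\f_a\to0$ when $t\to+\infty$. If on the contrary $\s\leq a$ (now $a=\amax$ is allowed), then $\one_{|x^\s|>R}\,e^{-itH_a}\f_a\to0$ when $R\to\infty$, uniformly in $t$. Two distinct partitions differ by some pair, so the corresponding states are asymptotically orthogonal. Hence
\[
\Omega:(\f_a)\mapsto\sum_ae^{-itH_a}\f_a
\]
is an isometry from $\bigoplus_a\Hc_{a,\rm bd}$ onto a closed subspace $\Fc$ of $\Bc$, invariant under translations. It commutes with the action of $G$, so $\Pi\Fc=\Omega\Hc_{\rm as}$.

\step We prove that $\Ec(H)\subset\Fc$ by induction (see Remark \ref{rem-ind}). The statement is trivial for $H^{\amin}$. Assume that it holds for $H^a$ for all $a\neq\amax$. Since $e^{-itH_a}=e^{-itp_a^2}\otimes e^{-itH^a}$, we then have $\Ec(H_a)\subset\Fc$ for these partitions.

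Let $I$ be as in Proposition \ref{prop-dense} and $u\in\Ec_I^0$. We write $\gamma_gu=\sum_a\gamma_{g_a}u$. By Proposition \ref{prop-transfer}, the terms with $a\neq\amax$ belong to $\Fc$. The remaining term belongs to $\Ec(H)$, so its norm has a limit. This limit is $0$ by \eqref{est2}, because $g_{\amax}$ has compact support. Thus $\gamma_gu\in\Fc$, and Proposition \ref{prop-dense} gives $\Ec_I\subset\Fc$.

Since $\Tc$ is closed and countable, it remains to consider the eigenspaces of $\HH$. Let $E\in\R$ and $\f\in\Hc$. By the mean ergodic theorem for contraction semigroups, the limit
\[
\omega=\lim_{S\to+\infty}\frac1S\int_0^Se^{isE}e^{-isH}\f\,ds
\]
exists and satisfies $H\omega=E\omega$. The same theorem for $e^{-is\HH}$ gives $\one_{\{E\}}(\HH)[\f]=[\omega]\in\Fc$. The translates of the classes $[\f]$ are dense in $\Ec(H)$, so $\one_{\{E\}}(\HH)\Ec(H)\subset\Fc$. This completes the induction.

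\step We now prove that $\Pi\Fc\subset\Ec(H)$. There is nothing to do for the component $\amax$. Let $a\neq\amax$, let $\zeta=\phi\otimes\omega$ be regular and let $u(t)=e^{-itH_a}\zeta$. If $f\in C_0^\infty(\R\setminus\Tc)$ satisfies $f(k^2+E)=1$ for $k\in\supp\hat\phi$, then $u^a_{f,\zeta}(t)-u(t)\to0$ in $\Kc_a$. By Proposition \ref{prop-transfer} we have $\Pi\gamma_{g_a}u\in\Ec(H)$.

We choose $\eta$ in Lemma \ref{lem-g} such that $|k^\s|>4\sqrt\eta\,|k|$ for $k\in Y$ and $\s\not\leq a$. If $x_a\in2tY$, $x^a$ stays in a bounded set and $t$ is large, then $g_a=c_a\jp{x_a}$ near $x$. The operators $\gamma_{g_a}$ and $\gamma_{\jp{x_a}}$ are bounded from $\Kc_a$ to $\Hc_a$, and $\omega$ is a limit in $\Kc^a$ of compactly supported functions. Therefore we have in $\Bc$
\[
\gamma_{g_a}u=c_a\gamma_{\jp{x_a}}u=2c_a|p_a|u .
\]
For the last equality we have used that $e^{itp_a^2}\frac{x_a}{\jp{x_a}}e^{-itp_a^2}$ converges strongly to $p_a/|p_a|$. Since $|p_a|$ is a bijection of the set of regular vectors, the inclusion follows by density.

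\step The projection $\Pi$ acts as the identity on $\Ec(H)$, so we have proved that $\Ec(H)=\Omega\Hc_{\rm as}$. We set $W\f=\Omega^{-1}[\f]$. This gives (i) and the formula for $\nr{W\f}$.

The operator $\HH$ is unitarily equivalent to a part of $\bigoplus_aP_a$, so it is bounded from below. Let $v\in\Ec(H)$ be orthogonal to all the classes $[\f]$. The function $s\mapsto\ip{e^{-is\HH}[\f]}v$ is continuous for $\Im s\leq0$, holomorphic for $\Im s<0$, and it vanishes for $s\geq0$. So it vanishes identically, and $v=0$. This proves (ii). Finally, if $q_\Theta=0$ then $W$ is an isometry with dense range, which gives (iii).
\end{proof}

\end{document}
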